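\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\title[Einstein metrics with maximal torus symmetry]{Rigidity of Einstein metrics with maximal torus symmetry on the five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C24, 53C25, 53C21, 57S15}

\begin{document}

\begin{abstract}
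The five-sphere carries infinitely many Einstein metrics invariant under a two-torus, and the spheres of dimensions six through nine carry infinitely many invariant under a maximal torus. We prove that an Einstein metric on $\sph^5$ invariant under a three-torus is round, with no assumption on its curvature. More generally, in every dimension $n\geq4$, an Einstein metric with $T^{n-2}$-symmetry on a closed simply connected manifold is determined up to homothety by the conformal type of its labelled orbit polygon. In Appendix A we show that the product metric is the unique one of least volume among normalized $T^4$-invariant Einstein metrics on $\sph^3\times\sph^3$.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M^n,g)$ is \emph{Einstein} if
\begin{equation}\label{eqn:Einstein}
\Ric=\Lambda g
\end{equation}
for a constant $\Lambda$. When $M$ is closed and $n\geq 3$, such metrics are the critical points of the normalized total scalar curvature
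\[
\E(g)=\Vol(g)^{-\frac{n-2}{n}}\int_M R_g\,dV_g .
\]
The round metric is the only Einstein metric on $\sph^2$ and on $\sph^3$, up to homothety. In higher dimensions there are others. C. B\"ohm \cite{Bohm} found infinitely many on $\sph^{p+q-1}$ that are invariant under $SO(p)\times SO(q)$, whenever $p,q\geq3$ and $p+q\leq10$. Many more on odd-dimensional spheres, including $\sph^5$, were obtained by C. Boyer, K. Galicki and J. Koll\'ar \cite{BGK}. It is therefore natural to ask how much symmetry forces an Einstein metric on $\sph^n$ to be round, and in particular whether a torus of the largest possible rank $\lfloor\frac{n+1}{2}\rfloor$ is enough.

For $n=4$ the answer is now known. T. Liu \cite{Liu} classified $T^2$-invariant Einstein four-manifolds with non-negative sectional curvature. The curvature assumption on $\sph^4$ was recently removed by K. Broder and R. Lafuente \cite{BL}, by M. Li and S. Sun \cite{LS}, and by X. Chen and C. Dong \cite{CD}. The first two of these papers also treat other four-manifolds. For instance, Li and Sun show that a toric Einstein metric is anti-self-dual when $b_2^+=0$ and conformally K\"ahler when $b_2^+=1$. New toric Einstein four-manifolds are constructed in \cite{BL,LS} and by T. Ozuch \cite{Ozuch}, and A. Chu and D. Stern \cite{CS} produce Einstein metrics on connected sums of $\sph^2\times\sph^2$ by a variational method.

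For $n=6,7,8,9$ the answer is negative: B\"ohm's metrics with $(p,q)=(3,4)$, $(4,4)$, $(3,6)$, $(4,6)$ are invariant under a maximal torus. To our knowledge the remaining case $n=5$ has been open. Our main result settles it.

\begin{thm}\label{thm:main}
Let $(M^5,g)$ be a closed simply connected Einstein manifold with $b_2(M)=0$. If $g$ has three linearly independent commuting Killing vector fields, then $(M,g)$ is a round sphere. In particular, every Einstein metric on $\sph^5$ that is invariant under an effective action of $T^3$ is round.
\end{thm}

\begin{remark}
Two Killing fields are not enough, because B\"ohm's metrics on $\sph^5$ are invariant under $SO(3)\times SO(3)$.
\end{remark}

Theorem \ref{thm:main} follows from a comparison that holds in all dimensions. If $T^{n-2}$ acts effectively and isometrically on a closed simply connected $n$-manifold, the orbit space is a polygon whose sides are labelled by their isotropy circles. We call two such polygons \emph{conformally equivalent} if there is a conformal map between them that respects the labels, see Definition \ref{def:equivalent}.

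\begin{thm}\label{thm:general}
Let $T=T^{n-2}$, $n\geq4$, act effectively and isometrically on closed simply connected $n$-manifolds $(M,g)$ and $(M',g')$ with conformally equivalent orbit polygons. Suppose that $g$ is Einstein.
\begin{enumerate}
\item There is a $T$-invariant metric $\tilde g$ conformal to $g'$ with $\E(\tilde g)\leq\E(g)$. Equality holds only if $(M',\tilde g)$ is isometric to $(M,g)$.
\item If $g'$ is also Einstein, then $(M',g')$ is homothetic to $(M,g)$.
\end{enumerate}
\end{thm}

\begin{remark}
The polygon has $k=b_2(M)+n-2$ sides. So for a given action, an invariant Einstein metric is determined by $k-3$ real numbers when $k\geq 3$. For $k\geq4$ we do not decide whether different values of these numbers can occur. Liu \cite{Liu} proved uniqueness in dimension four when the whole quotient metric is prescribed. In view of \cite{BL,CD,CS,LS}, we claim novelty only for $n\geq5$.
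\end{remark}

\begin{remark}
Part (1) shows that the $T^3$-equivariant Yamabe constant of every invariant conformal class on $\sph^5$ is at most that of the round class. The upper bound of Hebey and Vaugon \cite{HV} gives no information here, since the action has no finite orbit.
\end{remark}

Our strategy resembles that in the work of H.-D. Cao and C. He \cite{CH} on circle-symmetric deformations of the three-dimensional cigar soliton. They choose a gauge in which the size of the orbits does not vary. The remaining components of the variation are then governed by one scalar function on the orbit space, and the sign of the curvature forces that function to be trivial. We compare two metrics that need not be close. We make the orbit volumes agree by a conformal change. In this gauge the Einstein metric maximizes $\E$, see Proposition \ref{prop:maximum}. The one function left over is the conformal factor, and positive Ricci curvature controls it. Obata's theorem plays the role that the Martin representation plays in \cite{CH}.

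The computation behind Proposition \ref{prop:maximum} is related to Brill's formula for the mass of axisymmetric initial data \cite{Brill}, and to the convexity of the harmonic map energy as used by R. Schoen and X. Zhou \cite{SZ}. Conformal geometry on a two-dimensional orbit space was used to bound equivariant Yamabe invariants by B. Ammann, F. Madani and M. Pilca \cite{AMP}. The variational approach of \cite{CS} is also based on the total scalar curvature, and in dimension four our inequality may overlap with it.

Section 2 recalls the structure of the torus actions, the reduced Einstein equations and Obata's theorem. In Section 3 we compare two metrics with the same orbit volume. Theorems \ref{thm:general} and \ref{thm:main} are proved in Section 4. Appendix A applies the comparison to $\sph^3\times\sph^3$, where the polygon has a conformal modulus.

\section{Preliminaries}

Throughout, $m=n-2\geq2$ and $T=\R^m/2\pi\Z^m$. We identify $\xi\in\R^m$ with the Killing field it generates. The following description of the orbit space is classical.

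\begin{thm}\label{thm:structure}
Let $T$ act smoothly and effectively on a closed simply connected manifold $M^n$, and let $\Sigma=M/T$.
\begin{enumerate}
\item $\Sigma$ is a closed disc, and the action is free over its interior $\Sigma^\circ$. The boundary is divided by $k\geq 2$ vertices into $k$ sides. Over the $a$-th open side the isotropy group is a circle, generated by a primitive vector $v_a\in\Z^m$. Over a vertex it is the direct product of the two adjacent circles.
\item The vectors $v_1,\dots,v_k$ generate $\Z^m$, and $b_2(M)=k-m$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is proved in \cite{OR,KMP}; see also the summary in \cite{GK}. For (2), let $M_0\cong\Sigma^\circ\times T$ be the free part. Removing the orbits over the vertices, which have codimension four, does not change $H_1$ or $H_2$. Over each open side lies a connected submanifold of codimension two with oriented normal bundle. The Thom isomorphism therefore gives an exact sequence
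\[
H_2(T)\to H_2(M)\to\Z^k\to H_1(T)=\Z^m\to H_1(M)=0,
\]
in which the $a$-th generator of $\Z^k$ goes to $\pm v_a$. Hence the $v_a$ generate $\Z^m$, and the classes $v_a\wedge\xi$ with $\xi\in\Z^m$ generate $H_2(T)$. Each of these classes bounds a solid torus in $M$, so the first map is zero.
\end{proof}

Let $g$ be an invariant metric. On $M_0$ it has the form
\[
g=h+G_{ij}\,\theta^i\theta^j,\qquad d\theta^i=\Omega^i\,d\mu_h .
\]
Here $h$ is the quotient metric with area form $d\mu_h$, the form $\theta$ is the connection whose kernel is orthogonal to the orbits, and $G(\xi,\eta)=g(\xi,\eta)$. Set
\[
\rho=\sqrt{\det G},\qquad A=\tfrac12\,G^{-1}dG,\qquad |A|^2=h^{\alpha\beta}\tr(A_\alpha A_\beta).
\]
Then $\tr A=d\log\rho$, and $dV_g$ pushes forward to $(2\pi)^m\rho\,d\mu_h$. Gradients, divergences and Laplacians of objects on $\Sigma$ are taken with respect to $h$, and $K$ is its Gauss curvature. The standard formulas for the curvature of such a metric, see for example \cite[Section 4]{Lott}, read
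\begin{align}
R&=2K-2\Delta\log\rho-|\nabla\log\rho|^2-|A|^2-\tfrac12G(\Omega,\Omega),\label{eqn:scalar}\\
\Ric(\xi,\eta)&=-\rho^{-1}G\big(\dive(\rho A)\xi,\eta\big)+\tfrac12G(\Omega,\xi)\,G(\Omega,\eta),\label{eqn:vertical}\\
\Ric(\xi,\cdot)|_{\ker\theta}&=\pm\tfrac12\rho^{-1}*d\big(\rho\,G(\Omega,\xi)\big).\label{eqn:mixed}
\end{align}

\begin{definition}\label{def:equivalent}
The orbit polygons $(\Sigma,h)$ and $(\Sigma',h')$ of two such $T$-manifolds are \emph{conformally equivalent} if there is a homeomorphism $\varphi:\Sigma\to\Sigma'$ which preserves isotropy groups and is a conformal diffeomorphism on the interior. It may reverse orientation.
\end{definition}

\begin{example}\label{ex:models}
Suppose $v_1,\dots,v_m$ is a basis of $\Z^m$. Let $T$ act on $\C^m$ so that $v_a$ rotates the $a$-th coordinate with unit speed and fixes the others.

For $m=3$, the orbit polygon of the unit sphere $\sph^5\subset\C^3$ is a spherical triangle whose sides are labelled by $v_1,v_2,v_3$.

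For $m=4$, consider the product of spheres
\[
|z_1|^2+|z_3|^2=s^2,\qquad |z_2|^2+|z_4|^2=t^2.
\]
Its orbit polygon is the flat rectangle $[0,\frac{\pi s}{2}]\times[0,\frac{\pi t}{2}]$, with labels $v_1,v_2,v_3,v_4$ in cyclic order.
\end{example}

The next proposition is well known; its first assertion goes back to the circularity theorem of general relativity \cite{Carter}.

\begin{proposition}\label{prop:reduced}
If the invariant metric $g$ satisfies \eqref{eqn:Einstein}, then $\Omega=0$, $\Lambda>0$, and
\begin{equation}\label{eqn:reduced}
\dive(\rho A)=-\Lambda\rho\,I,\qquad \Delta\rho=-m\Lambda\rho .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eqn:mixed}, the function $\rho\,G(\Omega,\xi)$ is constant for each $\xi$. If $e_1,\dots,e_m$ is the standard basis of $\R^m$, this function equals
\[
\pm*\big(e_1^\flat\wedge\dots\wedge e_m^\flat\wedge d\xi^\flat\big).
\]
The latter is smooth on $M$ and vanishes on the singular orbits, where the $e_i$ are linearly dependent. So $\Omega=0$. Now \eqref{eqn:vertical} gives the first equation in \eqref{eqn:reduced}, and its trace is the second. Since $\rho$ is positive on $\Sigma^\circ$ and zero on $\partial\Sigma$, the maximum principle gives $\Lambda>0$.
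\end{proof}

Finally we recall Obata's theorem \cite{Obata}. Its first part is the consequence obtained by combining it with the solution of the Yamabe problem \cite{LP}. For $\Lambda>0$ that part is also the sharp Sobolev inequality under a positive lower Ricci bound \cite{BV}.

\begin{thm}\label{thm:Obata}
Let $(M^n,g)$, $n\geq3$, be a closed Einstein manifold and let $\tilde g$ be conformal to $g$. Then $\E(\tilde g)\geq\E(g)$. If $\tilde g$ has constant scalar curvature, then either $\tilde g$ is a constant multiple of $g$, or both metrics are those of round spheres.
\end{thm}

\section{Metrics with the same orbit volume}

In this section we first describe an arbitrary invariant metric near $\partial\Sigma$. We then derive an exact formula for the total scalar curvature of a metric that has the same orbit volume, and the same conformal polygon, as an Einstein metric.

Fix a point of $\partial\Sigma$ with isotropy group of dimension $j\in\{1,2\}$. Choose a basis $e_1,\dots,e_m$ of $\Z^m$ in which $e_1,\dots,e_j$ are the labels of the sides through this point. By the slice theorem, an invariant neighbourhood of the orbit is the product of $T^{m-j}$ and a ball in $\C^j\times\R^{2-j}$, where $e_a$ rotates the coordinate $z_a$ for $a\leq j$. Put $x_a=|z_a|$ for $a\leq j$. If $j=1$, let $x_2$ be the coordinate on $\R$. We call $(x_1,x_2)$ a \emph{boundary chart} of $\Sigma$.

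A function in this chart is \emph{even} if it extends smoothly to a neighbourhood of $0\in\R^2$ and is invariant under the reflections $x_a\mapsto-x_a$, $a\leq j$. The even functions are exactly the smooth invariant functions upstairs \cite{Schwarz,Whitney}. For $a\leq j$, an even function vanishing on $\{x_a=0\}$ is $x_a^2$ times an even function. Let $\Xi$ be the $m\times m$ matrix $\mathrm{diag}(x_1,\dots,x_j,1,\dots,1)$.

\begin{proposition}\label{prop:boundary}
In a boundary chart, every invariant metric has the following properties.
\begin{enumerate}
\item $h$ extends to a smooth metric near $0\in\R^2$ that is invariant under the reflections.
\item $G=\Xi H\Xi$, where $H$ is smooth and positive definite up to the boundary and $\det H$ is even.
\item For $a\leq j$, on $\{x_a=0\}$ we have $H_{aa}=h_{aa}$, and $H_{ab}=0$ for $b\neq a$.
\end{enumerate}
\end{proposition}

\begin{proof}
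Let $a\leq j$. The $g$-gradient of $x_a^2$ vanishes on $\{z_a=0\}$. So its inner product with the gradient of any smooth invariant function is $x_a^2$ times an even function. Hence $h^{11}$ and $h^{22}$ are even, and $h^{12}$ is $x_1\cdots x_j$ times an even function. The diagonal entries are bounded below by a positive constant, because $g$ is uniformly equivalent to the flat product metric on the neighbourhood. This proves (1).

The Killing field $e_a$ also vanishes on $\{z_a=0\}$. So $G_{ab}$ is $x_a^2$ times an even function for every $b$, and it is $x_a^2x_b^2$ times an even function if $b\leq j$ and $b\neq a$. Therefore $H=\Xi^{-1}G\,\Xi^{-1}$ is smooth, and $H_{ab}=0$ on $\{x_a=0\}$ for $b\neq a$. For the flat product metric $H$ is the identity, so $H$ is uniformly positive definite. Since $\det G=(x_1\cdots x_j)^2\det H$ is even, so is $\det H$.

Finally, $e_a$ rotates the normal planes of $\{z_a=0\}$ with unit speed. Thus the ratio of $|e_a|=x_a\sqrt{H_{aa}}$ to the distance from $\{z_a=0\}$ tends to $1$. That distance is $x_a\sqrt{h_{aa}}+o(x_a)$, which gives $H_{aa}=h_{aa}$.
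\end{proof}

By (1), isothermal coordinates make $\Sigma$ a compact Riemann surface with boundary; at a vertex one uses the square of such a coordinate. So $\Sigma$ is conformally a closed round disc with $k$ marked boundary points.

\begin{lemma}\label{lem:smooth}
Let $\varphi:\Sigma\to\Sigma'$ be a conformal equivalence, and use it to regard $h',G',\rho'$ as data on $\Sigma$. Then $(h',G')$ has the properties in Proposition \ref{prop:boundary} in the boundary charts of $\Sigma$. Moreover $h'=e^{2w}h$ with $w$ smooth up to the boundary, and $\rho/\rho'$ defines a smooth positive invariant function on $M'$.
\end{lemma}

\begin{proof}
Take boundary charts $x$ and $x'$ at corresponding points, using the same basis $e_1,\dots,e_m$. Extend $\varphi$ so that it commutes with the reflections. The extension is a homeomorphism which is conformal away from the coordinate axes. By the Schwarz reflection principle in isothermal coordinates, it is conformal everywhere, and hence is a diffeomorphism.

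It follows that $x_a'$ is $x_a$ times a positive even function for $a\leq j$, and that $\partial x_b'/\partial x_a=0$ on $\{x_a=0\}$ for $b\neq a$. Such a change of chart preserves (1)--(3). In particular, on $\{x_a=0\}$ it multiplies both $H'_{aa}$ and $h'_{aa}$ by $(\partial x_a'/\partial x_a)^2$. The function $\rho/\rho'=(\det H/\det H')^{1/2}$ is positive and even in either chart.
\end{proof}

The next lemma expresses the non-positive curvature of the space of inner products. We include the computation because we need the case of equality.

\begin{lemma}\label{lem:matrix}
Let $G$ and $G'$ be inner products on $\R^m$ depending smoothly on a real parameter. Put
\[
X=\tfrac12\log(G^{-1}G'),\qquad A=\tfrac12G^{-1}\dot G,\qquad A'=\tfrac12(G')^{-1}\dot G'.
\]
Then
\[
\tr(A'^2)-\tr(A^2)-2\tr(A\dot X)\geq0,
\]
and equality implies $\dot X=0$.
\end{lemma}

\begin{proof}
At the given value of the parameter, choose a $G$-orthonormal basis in which $X=\mathrm{diag}(\lambda_1,\dots,\lambda_m)$. Then $A$ is symmetric. Differentiating $GX=X^TG$ shows that $B=\dot X+[A,X]$ is symmetric too, and $\tr(A\dot X)=\tr(AB)$.

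For a pair of indices write $\tau=\lambda_i-\lambda_l$, so that $B_{il}=\dot X_{il}-\tau A_{il}$. Differentiating $G'=Ge^{2X}$ gives
\[
(e^XA'e^{-X})_{il}=e^{-\tau}A_{il}+\frac{\sinh\tau}{\tau}\dot X_{il}
=A_{il}\cosh\tau+B_{il}\frac{\sinh\tau}{\tau},
\]
where $\sinh\tau/\tau=1$ at $\tau=0$. This matrix is symmetric. The expression in the lemma is therefore $\sum_{i,l}q_\tau(A_{il},B_{il})$, with
\[
q_\tau(a,b)=a^2\sinh^2\tau+2ab\Big(\frac{\sinh\tau\cosh\tau}{\tau}-1\Big)+b^2\,\frac{\sinh^2\tau}{\tau^2}.
\]
We have $q_0(a,b)=b^2$ and $q_{-\tau}=q_\tau$. For $\tau>0$,
\[
0<\sinh\tau\cosh\tau-\tau<\sinh^2\tau,
\]
where the second inequality is $1-e^{-2\tau}<2\tau$. So $q_\tau$ is positive definite for $\tau\neq0$, and the sum is non-negative. If it vanishes, then $B_{il}=0$ and $\tau A_{il}=0$ for all $i,l$. Hence $\dot X=0$.
\end{proof}

For the rest of this section, $(M,g)$ and $(M',g')$ are as in Theorem \ref{thm:general}, with $\Ric_g=\Lambda g$. We identify their polygons by a conformal equivalence and impose the gauge condition
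\begin{equation}\label{eqn:gauge}
\rho'=\rho .
\end{equation}
Write $h'=e^{2w}h$ and $X=\frac12\log(G^{-1}G')$. Then \eqref{eqn:gauge} says that $\tr X=0$. On $\Sigma^\circ$ define
\[
D=|A'|^2-|A|^2-2h^{\alpha\beta}\tr(A_\alpha\,\partial_\beta X)+\tfrac12e^{2w}G'(\Omega',\Omega'),
\]
where $|A'|^2$ is computed with $h$. Applying Lemma \ref{lem:matrix} in two orthonormal directions shows that $D\geq0$, and that $D$ vanishes only at points where $dX=0$ and $\Omega'=0$.

\begin{proposition}\label{prop:identity}
Under the condition \eqref{eqn:gauge},
\begin{equation}\label{eqn:identity}
\int_{M'}R'\,dV_{g'}=\int_M\big(n\Lambda+2m\Lambda w-D\big)\,dV_g .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Sigma$ is a surface, $e^{2w}K'=K-\Delta w$ and $e^{2w}\Delta'=\Delta$. Apply \eqref{eqn:scalar} to both metrics. The terms in $\log\rho$ cancel, and $R=n\Lambda$, $\Omega=0$. We obtain
\[
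e^{2w}R'=n\Lambda-2\Delta w-2h^{\alpha\beta}\tr(A_\alpha\,\partial_\beta X)-D.
\]
By \eqref{eqn:reduced} and $\tr X=0$,
\begin{align*}
\rho\,\Delta w&=\dive(\rho\,dw-w\,d\rho)-m\Lambda\rho w,\\
\rho\,h^{\alpha\beta}\tr(A_\alpha\,\partial_\beta X)&=\dive\big(\rho\tr(AX)\big).
\end{align*}
Hence
\begin{equation}\label{eqn:pointwise}
\rho\,e^{2w}R'=\rho\,(n\Lambda+2m\Lambda w-D)-2\dive(\rho Y),
\end{equation}
where $Y$ is the one-form
\[
Y=dw-w\,d\log\rho+\tr(AX).
\]
It suffices to show that $Y$ is smooth up to $\partial\Sigma$. For then $\rho Y$ vanishes on $\partial\Sigma$, and integrating \eqref{eqn:pointwise} against $(2\pi)^md\mu_h$ gives \eqref{eqn:identity}.

In a boundary chart write $G=\Xi H\Xi$ and $G'=\Xi H'\Xi$. Put $L=\Xi^{-1}d\Xi$ and $Z=\frac12\log(H^{-1}H')$. The matrix $Z$ is smooth up to the boundary, and
\[
X=\Xi^{-1}Z\,\Xi,\qquad A=\tfrac12\,\Xi^{-1}\big(H^{-1}LH+L+H^{-1}dH\big)\Xi .
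\]
Since $HZH^{-1}=Z^T$ and $L$ is diagonal, $\tr(H^{-1}LHZ)=\tr(LZ)$. Thus
\[
\tr(AX)=\tr(LZ)+\tfrac12\tr(H^{-1}dH\,Z).
\]
Also $d\log\rho=\tr L+\frac12\,d\log\det H$. It follows that
\[
Y=\sum_{a\leq j}(Z_{aa}-w)\frac{dx_a}{x_a}+\text{(a smooth one-form)}.
\]
On $\{x_a=0\}$, Proposition \ref{prop:boundary}(3) shows that the $a$-th basis vector splits off in both $H$ and $H'$, and that
\begin{equation}\label{eqn:angle}
Z_{aa}=\frac12\log\frac{H'_{aa}}{H_{aa}}=\frac12\log\frac{h'_{aa}}{h_{aa}}=w .
\end{equation}
So $(Z_{aa}-w)/x_a$ is smooth, and so is $Y$.
\end{proof}

\begin{proposition}\label{prop:maximum}
Under the condition \eqref{eqn:gauge}, we have $\E(g')\leq\E(g)$. If equality holds, then $(M',g')$ is isometric to $(M,g)$.
\end{proposition}

\begin{proof}
Let $V$ and $V'$ be the two volumes, and let $\bar w$ be the mean of $w$ with respect to $dV_g$. By \eqref{eqn:gauge} and Jensen's inequality,
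\[
V'=\int_Me^{2w}\,dV_g\geq Ve^{2\bar w}.
\]
Since $D\geq0$ and $\Lambda>0$, Proposition \ref{prop:identity} gives
\[
\int_{M'}R'\,dV_{g'}\leq n\Lambda V\Big(1+\frac{2m}{n}\bar w\Big)\leq n\Lambda V\,e^{2m\bar w/n}\leq n\Lambda V\Big(\frac{V'}{V}\Big)^{m/n}.
\]
Dividing by $(V')^{m/n}$, we get $\E(g')\leq n\Lambda V^{2/n}=\E(g)$.

Suppose equality holds. The three inequalities then give, in order, $D=0$, $\bar w=0$, and $w$ constant. So $h'=h$, $\Omega'=0$, and $X$ is a constant matrix. The identity $G'=Ge^{2X}$ extends to $\partial\Sigma$ by continuity. On the $a$-th open side both $G$ and $G'$ have kernel $\R v_a$, so $v_a$ is an eigenvector of $X$. Its eigenvalue is $\log(|v_a|_{g'}/|v_a|_g)$, which tends to $w=0$ at that side by \eqref{eqn:angle}. The $v_a$ span $\R^m$, so $X=0$ and $G'=G$.

Both connections are flat over the disc $\Sigma^\circ$. Hence the free parts of $M$ and $M'$ are both isometric to $(\Sigma^\circ\times T,\,h+G)$. The singular orbits form a finite union of submanifolds of codimension at least two, so each manifold is the metric completion of its free part. The isometry therefore extends to $M$, and it is smooth by the Myers--Steenrod theorem.
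\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first prove the general comparison, by playing Proposition \ref{prop:maximum} against Theorem \ref{thm:Obata}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Identify the polygons by a conformal equivalence and set
\[
\tilde g=(\rho/\rho')^{2/m}g'.
\]
By Lemma \ref{lem:smooth} this is a smooth invariant metric on $M'$. Its quotient metric is conformal to $h'$, and its orbit volume function is $\rho$. So Proposition \ref{prop:maximum} applies to $g$ and $\tilde g$, and proves (1).

Now suppose that $g'$ is Einstein as well. By Theorem \ref{thm:Obata} and (1),
\[
\E(g')\leq\E(\tilde g)\leq\E(g).
\]
Exchanging the roles of $g$ and $g'$ gives $\E(g)\leq\E(g')$. Hence $\E(\tilde g)=\E(g)$, and $(M',\tilde g)$ is isometric to $(M,g)$. In particular $\tilde g$ has constant scalar curvature. By Theorem \ref{thm:Obata}, either $\tilde g$ is a constant multiple of $g'$, or both are round. In each case $g'$ is homothetic to $g$.
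\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The isometry group of $(M,g)$ is compact. The closure of the subgroup generated by the three Killing fields is therefore a torus of rank at least three. Let $T$ be a three-dimensional subtorus; it acts effectively.

By Theorem \ref{thm:structure}, the orbit polygon has $k=b_2(M)+3=3$ sides, and their labels $v_1,v_2,v_3$ form a basis of $\Z^3$. Let $T$ act on the round $\sph^5$ as in Example \ref{ex:models}, with the same labels. Each of the two polygons is conformally a disc with three marked boundary points. Any ordered triple of distinct points on the circle can be carried to any other by a conformal or anticonformal automorphism of the disc. So the two polygons are conformally equivalent. By Theorem \ref{thm:general}(2), $(M,g)$ is homothetic to the round sphere.
\end{proof}

\appendix

\section{Six-dimensional Einstein manifolds with four commuting Killing vector fields}

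In dimension six, the condition $b_2=0$ gives a quadrilateral, whose conformal modulus is not known in advance. Theorem \ref{thm:general}(1) still yields a sharp volume bound.

\begin{thm}\label{thm:six}
Let $(M^6,g)$ be closed and simply connected, with $b_2(M)=0$ and $\Ric=2g$. If $T^4$ acts effectively by isometries, then $\Vol(g)\geq4\pi^4$. Equality holds if and only if $(M,g)$ is the product of two unit three-spheres.
\end{thm}

We need a Sobolev inequality on $\sph^3\times\sph^3$ that treats the two factors separately. All integrals and norms in the next lemma use probability measures on unit spheres, and $\nabla_1,\nabla_2$ are the gradients along the two factors.

\begin{lemma}\label{lem:Sobolev}
Let $u$ be a smooth positive $T^4$-invariant function on $\sph^3\times\sph^3$, and put
\[
P=5\|\nabla_1u\|_2^2+6\|u\|_2^2,\qquad Q=5\|\nabla_2u\|_2^2+6\|u\|_2^2 .
\]
Then $6\|u\|_3^2\leq\sqrt{PQ}$, with equality only if $u$ is constant.
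\end{lemma}

\begin{proof}
On the unit two-sphere, $\|f\|_6^2\leq\|f\|_2^2+2\|\nabla f\|_2^2$ for every smooth $f$, see \cite{Beckner,BV}. A $T^2$-invariant function on $\sph^3$ descends under the Hopf map to the two-sphere of radius $\frac12$. It therefore satisfies
\[
\|f\|_6^2\leq\|f\|_2^2+\tfrac12\|\nabla f\|_2^2 .
\]
Apply this in each variable of $u(x,y)$. Since $\frac12<\frac56$,
\[
\int\|u(\cdot,y)\|_6^2\,dy\leq\frac P6,\qquad \int\|u(x,\cdot)\|_6^2\,dx\leq\frac Q6,
\]
and both are equalities only if $u$ is constant. Using H\"older's inequality in $x$ and in $y$, and then Minkowski's integral inequality, we get
\begin{align*}
\|u\|_3^3&\leq\int\|u(\cdot,y)\|_6^{3/2}\,\|u(\cdot,y)\|_2^{3/2}\,dy\\
&\leq\Big(\int\|u(\cdot,y)\|_6^2\,dy\Big)^{3/4}\Big(\int\|u(\cdot,y)\|_2^6\,dy\Big)^{1/4}\\
&\leq\Big(\int\|u(\cdot,y)\|_6^2\,dy\Big)^{3/4}\Big(\int\|u(x,\cdot)\|_6^2\,dx\Big)^{3/4}.
\end{align*}
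The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
By Theorem \ref{thm:structure}, the polygon has four sides and their labels form a basis of $\Z^4$. Every conformal quadrilateral is equivalent to a rectangle. So for suitable radii $s,t$, the polygon is conformally equivalent to that of the product metric $g_{s,t}$ in Example \ref{ex:models}.

Theorem \ref{thm:general}(1) provides a positive invariant function $u$ with $\E(g)\geq\E(u\,g_{s,t})$. The metric $g_{s,t}$ has volume $4\pi^4s^3t^3$ and scalar curvature $6s^{-2}+6t^{-2}$. The transformation law of the scalar curvature in dimension six and Lemma \ref{lem:Sobolev} give
\[
\E(u\,g_{s,t})=(4\pi^4)^{1/3}\,\frac{\frac ts P+\frac st Q}{\|u\|_3^2}
\geq(4\pi^4)^{1/3}\,\frac{2\sqrt{PQ}}{\|u\|_3^2}\geq12\,(4\pi^4)^{1/3}.
\]
Since $\E(g)=12\,\Vol(g)^{1/3}$, this proves the inequality.

If equality holds, then $u$ is constant. Hence $P=Q$ and $s=t$. Also $\E(g)=\E(u\,g_{s,t})$, so $g$ is isometric to $u\,g_{s,s}$. The normalization $\Ric=2g$ forces both factors to have radius one. Conversely, the product of two unit spheres has volume $4\pi^4$.
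\end{proof}

\end{document}
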